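\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\NC}{NC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eul}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Shellability of noncrossing partition posets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the noncrossing partition poset is EL-shellable for every Coxeter group of finite rank and every Coxeter element. This was previously known for finite, affine and rank three Coxeter groups. Our labels form a well-ordered set, and come from the signed perpendicular reduction of Igusa--Todorov and Buan--Marsh. It follows that every open interval is homotopy equivalent to a wedge of spheres, which we enumerate.
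\end{abstract}

\maketitle

\section*{Introduction}

A \emph{noncrossing partition} in a Coxeter group $W$ is a prefix of a shortest factorization of a fixed Coxeter element $c$ into reflections. These elements form a graded poset $\NC(W,c)$, introduced for finite $W$ in the study of Artin groups \cite{bessis,bw}. For Weyl groups it also appears in representation theory, as the poset of subcategories generated by exceptional sequences over a hereditary algebra \cite{int,is,hk}.

The poset $\NC(W,c)$ is EL-shellable when $W$ is finite. This goes back to Bj\"orner and Edelman in type $A$ \cite{bjorner}, and was proved uniformly by Athanasiadis, Brady and Watt \cite{abw}. Paolini and Salvetti \cite{ps} proved it for affine $W$, as a step in their proof of the $K(\pi,1)$ conjecture for affine Artin groups. Delucchi, Paolini and Salvetti \cite{dps} proved it in rank three. Whether it holds for all Coxeter groups is one of the questions raised by this approach to Artin groups \cite{paolini,dps}. To our knowledge it has remained open, even for Weyl groups of wild quivers. In general the poset is infinite and need not be a lattice.

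In this article we answer the question positively, with no assumption on $W$ or $c$ (Theorem~\ref{main-int}). We also determine the homotopy type of every interval (Corollary~\ref{spheres}).

Our first source is the theory of signed exceptional sequences of Igusa and Todorov \cite{it}, in the form given to it by Buan and Marsh \cite{bm}. For a $\tau$-rigid module $U$, Buan and Marsh pass to the perpendicular category $J(U)$, whose projective objects may carry a sign. By exchanging the Bongartz and co-Bongartz complements of $U$, they show that these projectives are of two kinds: some come from modules generated by $U$, and the others from vertices outside the support of $U$. We prove a version of this exchange for roots (Lemma~\ref{exchange}). It shows that a cover relation in $\NC(W,c)$ either adds a simple object to a subcategory, or removes a simple object from the perpendicular category. We label the cover by this simple object, with a sign recording which case occurs. Barnard and Hanson \cite{bh} used $\tau$-exceptional sequences in a different way to obtain EL-labellings for representation-directed algebras.

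Our second source is the work of Biane and Josuat-Verg\`es \cite{bj}. For finite $W$ they studied the relations $\sqsubseteq$ and $\ll$ used below, and connected them with the Bruhat order and the Kreweras complement. Sections~\ref{sec-red} and \ref{sec-exc} extend the part of their theory that we need to arbitrary $W$. To reach groups which are not Weyl groups, we unfold the Coxeter graph to a quiver. Such unfoldings are well known \cite{crisp}, and the tensor product form that we use is taken from Heng \cite{heng}.

The labellings in \cite{abw,ps,dps} assign the reflection $t$ to a cover $u\lessdot ut$, and rest on a geometric choice of a total order on the reflections. Ours is different, and we do not decide whether a suitable order on the reflections always exists. Such an order cannot in general be a well-order (see Section~\ref{ex1}), whereas our labels are well-ordered.

Section~\ref{sec-not} fixes notation and states the main result. In Section~\ref{sec-unf} we obtain the one fact about roots for which we need modules. In Sections~\ref{sec-red} and \ref{sec-exc} we study the two kinds of cover relation. The main result is proved in Section~\ref{sec-main}, and Section~\ref{sec-ex} contains examples.

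\section{Notation and main result}\label{sec-not}

Let $W$ be a Coxeter group with generators $s_1,\dots,s_n$, Coxeter matrix $(m_{ij})$ and length function $\ell$. We number the generators so that the chosen Coxeter element is $c=s_1\cdots s_n$. The \emph{rank} $\ell_T(w)$ of $w\in W$ is the least number of reflections with product $w$. Write $u\leq w$ if $\ell_T(u)+\ell_T(u^{-1}w)=\ell_T(w)$, and put
$$\NC=\NC(W,c)=\{w\in W\mid w\leq c\}.$$
Cover relations are denoted by $\lessdot$.

Let $V$ be the geometric representation of $W$, which is faithful. It has a basis of simple roots $\alpha_1,\dots,\alpha_n$, and a symmetric form with $(\alpha_i,\alpha_j)=-2\cos(\pi/m_{ij})$. A root $\beta$ gives the reflection $s_\beta(x)=x-(\beta,x)\beta$. For $\beta>0$ we have $\ell(ws_\beta)<\ell(w)$ if and only if $w\beta<0$. The \emph{height} $\hgt\beta$ is the sum of the coordinates of $\beta$. The \emph{Euler form} is the bilinear form given by
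$$\eul{\alpha_i}{\alpha_j}=\begin{cases}(\alpha_i,\alpha_j), & i<j;\\ 1,& i=j;\\ 0,& i>j.\end{cases}$$
It is non-degenerate, and $(x,y)=\eul xy+\eul yx$. In particular $\eul\beta\beta=1$ for every root $\beta$.

A \emph{factorization} of $w$ is a tuple $(\beta_1,\dots,\beta_r)$ of positive roots with $w=s_{\beta_1}\cdots s_{\beta_r}$ and $r=\ell_T(w)$. A \emph{Hurwitz move} replaces two consecutive entries $(\beta,\gamma)$ by $(\pm s_\beta\gamma,\beta)$ or by $(\gamma,\pm s_\gamma\beta)$, the sign being chosen to give a positive root. Using such moves, one sees that a subsequence of a factorization of $w$ is a factorization of an element $u\leq w$. We set $\Phi(w)=\{\beta>0\mid s_\beta\leq w\}$. This is the set of roots occurring in factorizations of $w$.

We need two known results, both valid for all Coxeter groups.

\begin{theorem}\cite{is,bdsw}\label{transitive}
We have $\ell_T(c)=n$, and any two factorizations of $c$ are related by Hurwitz moves.
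\end{theorem}

\begin{proposition}\cite[Proposition 2.2]{bdsw}\label{valley}
Let $u,x\in W$. Any factorization of $x$ can be transformed by Hurwitz moves into a factorization $(\beta_1,\dots,\beta_r)$ such that the lengths $\ell(us_{\beta_1}\cdots s_{\beta_i})$, for $0\leq i\leq r$, first strictly decrease and then strictly increase. Either part may be empty.
\end{proposition}

For $w\in\NC$ we put $J(w)=cw^{-1}$. This is the analogue of the perpendicular category. The map $J$ is an order-reversing bijection of $\NC$, with order-reversing inverse $y\mapsto y^{-1}c$.

\begin{lemma}\label{linear}
Let $(\beta_1,\dots,\beta_r)$ be a factorization of $w\in\NC$.
\begin{itemize}
\item[(a)] We have $\eul{\beta_j}{\beta_i}=0$ for $i<j$. The $\beta_i$ are linearly independent, and their span $V_w$ depends only on $w$.
\item[(b)] We have $V_{J(w)}=\{x\in V\mid \eul yx=0\text{ for all }y\in V_w\}$.
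\item[(c)] For $x\in V$ and $y\in V_w$, we have $wx-x\in V_w$ and $\eul y{wx}=-\eul xy$.
\item[(d)] The subspace $V_w$ determines $w$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\eul\gamma\beta=0$, then $\eul\beta{s_\beta\gamma}=0=\eul{s_\gamma\beta}\gamma$. So the vanishing in (a) is preserved by Hurwitz moves. It holds for $(\alpha_1,\dots,\alpha_n)$, and hence for all factorizations of $c$, by Theorem~\ref{transitive}. Now append to $(\beta_1,\dots,\beta_r)$ a fixed factorization of $w^{-1}c$. We obtain the vanishing for $w$, and hence linear independence. Counting dimensions, the span of the $\beta_i$ is the common kernel of the forms $\eul\gamma-$, where $\gamma$ runs through the appended roots. This proves (a). Part (b) follows in the same way from $c=J(w)w$.

The first claim in (c) is clear. For the second we use induction on $r$. Write $w=s_{\beta_1}w'$ and $z=w'x$. If $y\in V_{w'}$, then $\eul y{\beta_1}=0$, so $\eul y{wx}=\eul yz=-\eul xy$. Since $z-x\in V_{w'}$, we also have
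$$\eul{\beta_1}{wx}=\eul{\beta_1}z-(\beta_1,z)=-\eul z{\beta_1}=-\eul x{\beta_1}.$$
Finally, the Euler form is non-degenerate on $V_w$ by (a). So (c) determines the action of $w$ on $V$, giving (d).
\end{proof}

\begin{definition}
An \emph{EL-labelling} of a bounded graded poset is a map from its cover relations to a totally ordered set, with the following property. Each closed interval has exactly one maximal chain whose labels, read upwards, are increasing, and this chain lexicographically precedes all other maximal chains of the interval. A poset with such a labelling is \emph{EL-shellable}.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main-int}
For every Coxeter group $W$ of finite rank and every Coxeter element $c$, the poset $\NC(W,c)$ has an EL-labelling with values in a well-ordered set.
\end{theorem}

We say that $w\in\NC$ has \emph{full support} if $V_w$ lies in no coordinate hyperplane of $V$.

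\begin{corollary}\label{cor-int}
The poset $\NC(W,c)$ is Cohen--Macaulay. If $n\geq2$, then its proper part is homotopy equivalent to a wedge of $(n-2)$-spheres, indexed by the noncrossing partitions with full support.
\end{corollary}

By \cite{hk}, both statements apply to the poset of wide subcategories generated by exceptional sequences over any finite dimensional hereditary algebra.

\section{Unfolding}\label{sec-unf}

In this section we realize each root in $\Phi(c)$ by a family of exceptional representations of a quiver. Only Proposition~\ref{projective} and Lemma~\ref{finite} are used later.

For each $i<j$ with $m_{ij}\geq3$ we choose a symmetric matrix. If $m_{ij}$ is finite, we take the adjacency matrix of a path with $m_{ij}-1$ vertices. Its eigenvalues are $2\cos(k\pi/m_{ij})$ for $0<k<m_{ij}$. If $m_{ij}=\infty$, we take the $1\times1$ matrix $(2)$. In both cases there is an eigenvector with positive entries and eigenvalue $2\cos(\pi/m_{ij})$.

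Let $\R^I$ be the tensor product of the spaces on which these matrices act, and let $p=(p_a)_{a\in I}$ be the tensor product of the positive eigenvectors. Let $M_{ij}=M_{ji}$ be the chosen matrix acting on its own tensor factor, and put $M_{ij}=0$ if $m_{ij}=2$. The $M_{ij}$ are commuting symmetric matrices with non-negative integer entries, and
$$M_{ij}\,p=-(\alpha_i,\alpha_j)\,p\qquad(i\neq j).$$

Let $Q$ be the acyclic quiver with vertices $(i,a)$, for $1\leq i\leq n$ and $a\in I$, and with $(M_{ij})_{ab}$ arrows from $(i,a)$ to $(j,b)$ when $i<j$. We consider finite dimensional complex representations of $Q$. Their dimension vectors lie in $K=V\otimes\R^I$, where the vertex $(i,a)$ corresponds to $e_{i,a}=\alpha_i\otimes e_a$. The Euler form $\dim\Hom-\dim\Ext^1$ of $Q$ is also written $\eul--$.

Let $\sigma_i$ be the product of the commuting simple reflections of $K$ at the vertices $(i,a)$, $a\in I$. Define $\iota\colon V\to K$ and $\rho\colon K\to V$ by $\iota(x)=x\otimes p$ and $\rho(e_{i,a})=p_a\alpha_i$.

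\begin{lemma}\label{action}
The assignment $s_i\mapsto\sigma_i$ defines an action of $W$ on $K$. The maps $\iota$ and $\rho$ are equivariant, and $\eul{\iota x}y=\eul x{\rho y}$ for $x\in V$ and $y\in K$.
\end{lemma}

\begin{proof}
For $q\in\R^I$ and $j\neq i$ we have
$$\sigma_i(\alpha_i\otimes q)=-\alpha_i\otimes q,\qquad \sigma_i(\alpha_j\otimes q)=\alpha_j\otimes q+\alpha_i\otimes M_{ij}q.$$
The space $\R^I$ has a basis of common eigenvectors $q$ of the $M_{ij}$. On $V\otimes q$, the $\sigma_i$ act as the basic reflections for the symmetric form whose off-diagonal entries are the negatives of the eigenvalues. If $m_{ij}<\infty$, the relevant eigenvalue is $2\cos(k\pi/m_{ij})$ with $0<k<m_{ij}$. Then $\sigma_i\sigma_j$ rotates a positive definite plane through $2k\pi/m_{ij}$ and fixes its orthogonal complement. So the Coxeter relations hold.

The remaining claims are checked on basis vectors, using that $M_{ij}$ is symmetric with eigenvector $p$.
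\end{proof}

For each positive root $\beta$ of $W$, fix an expression $\beta=g\alpha_i$ with $g\in W$, and put $\beta^a=ge_{i,a}$ for $a\in I$. These are real roots of $Q$, and $s_\beta$ acts on $K$ as the product of the commuting reflections in the $\beta^a$. By Lemma~\ref{action}, we have $\rho(\beta^a)=p_a\beta$, so each $\beta^a$ is positive. We also have $\iota(\beta)=\sum_ap_a\beta^a$. Hence
\begin{equation}\label{weights}
p_b\eul\beta\gamma=\sum_{a\in I}p_a\eul{\beta^a}{\gamma^b}\qquad\text{for all }b\in I.
\end{equation}

Recall that an indecomposable representation $E$ is \emph{exceptional} if $\Ext^1(E,E)=0$. It is then determined by its dimension vector. A sequence $(E_1,\dots,E_N)$ of exceptional representations is an \emph{exceptional sequence} if $\Hom(E_j,E_i)=0=\Ext^1(E_j,E_i)$ for $i<j$. It is \emph{complete} if $N$ is the number of vertices.

\begin{lemma}\label{lift}
Let $(\beta_1,\dots,\beta_n)$ be a factorization of $c$. Then there is a complete exceptional sequence with dimension vectors $(\beta_1^a)_{a\in I},\dots,(\beta_n^a)_{a\in I}$, in this order.
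\end{lemma}

\begin{proof}
The reflections in these $n|I|$ roots have product $\sigma_1\cdots\sigma_n$, which is a Coxeter element of the Weyl group of $Q$. By Theorem~\ref{transitive} for that group, the sequence is obtained by Hurwitz moves from the sequence of simple roots of $Q$. The simple representations, in this order, form a complete exceptional sequence. Moreover, each Hurwitz move is realized by a mutation of complete exceptional sequences \cite{cb}.
\end{proof}

For $\beta\in\Phi(c)$, let $E_\beta^a$ be the exceptional representation with dimension vector $\beta^a$. Let $d(\beta)$ be the least of the total dimensions of the $E_\beta^a$, $a\in I$.

\begin{proposition}\label{projective}
Let $w\in\NC$ and $\beta,\gamma\in\Phi(w)$, and assume that $w\beta<0$.
\begin{itemize}
\item[(a)] Either $\eul\beta\gamma=0$ or $\eul\beta\gamma\geq1$.
\item[(b)] If $\gamma\neq\beta$ and $\eul\gamma\beta>0$, then $w\gamma<0$ and $d(\gamma)<d(\beta)$.
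\end{itemize}
\end{proposition}

\begin{proof}
Let $r=\ell_T(w)$ and fix a factorization of $w^{-1}c$. Let $\W$ be the category of representations $X$ with $\Hom(E,X)=0=\Ext^1(E,X)$ for all $E=E^a_\eta$ with $\eta$ in this factorization. This is an exact abelian subcategory, closed under extensions, and equivalent to the category of representations of an acyclic quiver with $r|I|$ vertices \cite{gl,schofield}. By Lemma~\ref{lift}, it contains $E_\eta^a$ for all $\eta\in\Phi(w)$, and any factorization of $w$ lifts to a complete exceptional sequence in $\W$.

The computation in Lemma~\ref{linear}(c), applied to the lifted sequence, shows that $w$ preserves the span of the dimension vectors of $\W$ and satisfies $\eul y{wx}=-\eul xy$ there. Thus $w$ acts as the Coxeter transformation of $\W$. It therefore sends the dimension vector of an indecomposable object $X$ of $\W$ to a negative vector precisely when $X$ is projective in $\W$. Since $\rho(w\eta^a)=p_aw\eta$, we conclude that, for $\eta\in\Phi(w)$ and any $a\in I$,
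\begin{equation}\label{relproj}
w\eta<0\iff E_\eta^a\text{ is projective in }\W.
\end{equation}

In particular, all $E_\beta^a$ are projective in $\W$. So each $\eul{\beta^a}{\gamma^b}$ is a non-negative integer. Part (a) follows from \eqref{weights}, by choosing $b$ with $p_b$ minimal.

For (b), choose $b$ with $\dim E_\beta^b=d(\beta)$. By \eqref{weights}, with $\beta$ and $\gamma$ interchanged, there is a non-zero map $E_\gamma^a\to E_\beta^b$ for some $a$. Since $\W$ is hereditary, its image is projective in $\W$. As $E_\gamma^a$ is indecomposable, the map is injective and $E_\gamma^a$ is projective in $\W$. So $w\gamma<0$ by \eqref{relproj}. The map is not an isomorphism, as otherwise $p_a\gamma=p_b\beta$ and hence $\gamma=\beta$. Therefore $d(\gamma)<d(\beta)$.
\end{proof}

\begin{lemma}\label{finite}
There are only finitely many positive roots of bounded height.
\end{lemma}

\begin{proof}
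Choose $a$ with $p_a$ minimal. The equality $\rho(\beta^a)=p_a\beta$ shows that $\beta^a$ determines $\beta$, and that the sum of its coordinates is at most $\hgt\beta$. These coordinates are non-negative integers.
\end{proof}

\section{Reduction}\label{sec-red}

We next show that each noncrossing partition has its own system of simple roots. Let $C(w)\subseteq V_w$ be the convex cone generated by $\Phi(w)$. Note that $C(u)\subseteq C(w)$ when $u\leq w$. A factorization $(\delta_1,\dots,\delta_r)$ is called \emph{simple} if $(\delta_i,\delta_j)\leq0$ for $i\neq j$.

\begin{proposition}\label{simple}
Every $w\in\NC$ has a simple factorization. Let $(\delta_1,\dots,\delta_r)$ be one, and put $\pi_i=s_{\delta_r}\cdots s_{\delta_{i+1}}\delta_i$.
\begin{itemize}
\item[(a)] We have $\pi_i\in\Phi(w)$ and $w\pi_i<0$. The element $ws_{\pi_i}$ has the factorization obtained by omitting $\delta_i$. The forms $\eul{\pi_i}-$ are the coordinate functions on $V_w$ for the basis $\delta_1,\dots,\delta_r$.
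\item[(b)] In this basis, each coordinate of a root $\gamma\in\Phi(w)$ is either $0$ or at least $1$. In particular, $C(w)$ is the simplicial cone generated by the $\delta_i$.
\end{itemize}
\end{proposition}

\begin{proof}
We prove existence by induction on the rank, and may assume $w\neq1$. Proposition~\ref{valley}, with $u=1$, gives a factorization of $w$ along which the length increases. Its last root $\beta$ satisfies $w\beta<0$. Among all $\beta\in\Phi(w)$ with $w\beta<0$, choose one with $d(\beta)$ minimal. By induction, $ws_\beta$ has a simple factorization $(\delta_1,\dots,\delta_{r-1})$. Appending $\beta$ gives a factorization of $w$. We have $(\delta_i,\beta)=\eul{\delta_i}\beta$ by Lemma~\ref{linear}(a), and this is at most $0$ by Proposition~\ref{projective}(b) and the choice of $\beta$. So the factorization is simple.

Now take any simple factorization. The reflection $s_{\delta_j}$ adds a non-negative multiple of $\delta_j$ to any non-negative combination of the other $\delta_k$. Hence $\pi_i$ is $\delta_i$ plus a non-negative combination of the $\delta_j$ with $j>i$. For the same reason, $w\pi_i=-s_{\delta_1}\cdots s_{\delta_{i-1}}\delta_i$ is negative. Moving $\delta_i$ to the right by Hurwitz moves gives the factorization
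$$(\delta_1,\dots,\delta_{i-1},\delta_{i+1},\dots,\delta_r,\pi_i)$$
of $w$. Thus $\eul{\pi_i}{\delta_j}=0$ for $j\neq i$, and so $\eul{\pi_i}{\delta_i}=\eul{\pi_i}{\pi_i}=1$. This proves (a). Part (b) follows from (a) and Proposition~\ref{projective}(a).
\end{proof}

By (b), the set $\Delta(w)=\{\delta_1,\dots,\delta_r\}$ consists of the roots on the extreme rays of $C(w)$, so it depends only on $w$. It determines $w$, by Lemma~\ref{linear}(d). For $A\subseteq\Delta(w)$, the corresponding subsequence of a simple factorization is a simple factorization of an element $w_A\leq w$. We have $\Delta(w_A)=A$, and $w_A\leq w_B$ when $A\subseteq B$.

\begin{definition}
Let $u\leq w$ in $\NC$. The \emph{support} $\supp_w(u)$ is the smallest subset of $\Delta(w)$ whose span contains $V_u$. We write $u\sqsubseteq w$ if $\Delta(u)\subseteq\Delta(w)$, and $u\ll w$ if $\supp_w(u)=\Delta(w)$.
\end{definition}

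Both relations are reflexive, and $\sqsubseteq$ is clearly transitive. By Proposition~\ref{simple}(b), we have $u\ll w$ if and only if every linear form which is non-negative on $C(w)$ and zero on $V_u$ is zero on $V_w$.

\begin{lemma}\label{orders}
Let $u\leq v\leq w$ in $\NC$.
\begin{itemize}
\item[(a)] If $u\ll v$, then $\supp_w(u)=\supp_w(v)$. In particular, $\ll$ is transitive.
\item[(b)] If $u\sqsubseteq w$, then $u\sqsubseteq v$.
\end{itemize}
\end{lemma}

\begin{proof}
The coordinate functions for $\Delta(w)$ are non-negative on $C(v)$. So if $u\ll v$ and one of them vanishes on $V_u$, then it vanishes on $V_v$. This gives (a). For (b), a root in $\Delta(u)$ lies in $C(v)$ and spans an extreme ray of $C(w)$. It therefore spans an extreme ray of $C(v)$.
\end{proof}

\begin{lemma}\label{covers}
Let $u\lessdot v=us_\beta$ in $\NC$, with $\beta>0$. If $v\beta<0$, then $u\sqsubseteq v$. If $v\beta>0$, then $u\ll v$. The two relations cannot both hold.
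\end{lemma}

\begin{proof}
The last claim is clear. If $u\ll v$ fails, then $V_u$ is spanned by $\Delta(v)\setminus\{\delta_i\}$ for some $i$, by dimension. Lemma~\ref{linear}(d) and Proposition~\ref{simple}(a) then give $u=vs_{\pi_i}$. So $u\sqsubseteq v$, $\beta=\pi_i$ and $v\beta<0$.

Conversely, assume $v\beta<0$. The form $\eul\beta-$ is non-negative on $C(v)$ by Proposition~\ref{projective}(a). It vanishes on $V_u$ by Lemma~\ref{linear}(a), but not on $\beta$. So $u\ll v$ fails.
\end{proof}

We speak of \emph{$\sqsubseteq$-covers} and \emph{$\ll$-covers}. By the lemma, these are the covers along which $\ell$ increases and decreases, respectively.

\begin{proposition}\label{middle}
Let $u\leq w$ in $\NC$. There is a unique $m\in\NC$ with $u\ll m\sqsubseteq w$, and it satisfies $\Delta(m)=\supp_w(u)$. Some maximal chain of $[u,w]$ consists of $\ll$-covers from $u$ to $m$, followed by $\sqsubseteq$-covers from $m$ to $w$.
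\end{proposition}

\begin{proof}
Apply Proposition~\ref{valley} with $x=u^{-1}w$. By Lemma~\ref{covers}, we obtain a maximal chain of $[u,w]$ consisting of $\ll$-covers followed by $\sqsubseteq$-covers. The element $m$ between the two parts satisfies $u\ll m\sqsubseteq w$, by transitivity. For any such $m$, Lemma~\ref{orders}(a) gives $\supp_w(u)=\supp_w(m)=\Delta(m)$.
\end{proof}

We record a consequence which is not needed for the main result. For Weyl groups of hereditary algebras it is known from \cite{is,hk}.

\begin{corollary}
Let $w\in\NC$, and let $W_w$ be the subgroup generated by the $s_\delta$ with $\delta\in\Delta(w)$. These reflections are Coxeter generators of $W_w$, the element $w$ is a Coxeter element for them, and $[1,w]=\NC(W_w,w)$.
\end{corollary}

\begin{proof}
By Dyer \cite{dyer}, a set of reflections is the canonical set of Coxeter generators of the subgroup it generates if and only if this holds for each pair in the set. So for the first two claims we may assume $\Delta(w)=\{\delta,\delta'\}$. Then every reflection of the dihedral group $W_w$ lies below $w$, so its positive root lies in $C(w)$. Hence $\delta$ and $\delta'$ are the canonical simple roots.

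By Proposition~\ref{valley} with $u=1$, every factorization of $w$ is related by Hurwitz moves to one whose partial products form a chain of $\sqsubseteq$-covers. These partial products have the form $w_A$, and so lie in $W_w$. Thus all factorizations of $w$ consist of roots of $W_w$, which gives the last claim.
\end{proof}

\section{Exchange}\label{sec-exc}

The $\sqsubseteq$-covers add a root to $\Delta(u)$. The aim of this section is to show that the $\ll$-covers remove a root from $\Delta(J(u))$. We write $\supp(u)=\supp_c(u)$, which is a subset of $\Delta(c)=\{\alpha_1,\dots,\alpha_n\}$.

\begin{lemma}\label{exchange}
Let $u\lessdot v=us_\beta$ in $\NC$, with $\beta>0$.
\begin{itemize}
\item[(a)] If $c\beta>0$, then $u\ll v$ if and only if $J(v)\sqsubseteq J(u)$.
\item[(b)] If $c\beta<0$, then $u\sqsubseteq v$, $J(v)\sqsubseteq J(u)$ and $\supp(u)\neq\supp(v)$.
\end{itemize}
Consequently, $u\ll v$ if and only if $J(v)\sqsubseteq J(u)$ and $\supp(u)=\supp(v)$.
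\end{lemma}

\begin{proof}
Write $u\beta=\varepsilon\gamma$, with $\gamma>0$ and $\varepsilon=\pm1$. Since $v\beta=-u\beta$, Lemma~\ref{covers} shows that $u\ll v$ if and only if $\varepsilon=-1$.

We have $v=s_\gamma u$, so $J(v)\lessdot J(u)=J(v)s_\gamma$. By Lemma~\ref{covers} again, $J(v)\sqsubseteq J(u)$ if and only if the root
$$J(u)\gamma=cu^{-1}\gamma=\varepsilon\,c\beta$$
is negative. This proves (a).

Now assume $c\beta<0$. As $s_1\cdots s_n$ is a reduced word, $\beta=s_n\cdots s_{i+1}\alpha_i$ for some $i$. By Proposition~\ref{simple}(a) for $c$, the form $\eul\beta-$ is the $i$th coordinate function on $V$. It vanishes on $V_u$ and takes the value $1$ on $\beta\in V_v$. So $\alpha_i$ lies in $\supp(v)$ but not in $\supp(u)$. Since $u\beta-\beta\in V_u$, the $i$th coordinate of $u\beta$ is also $1$. Hence $\varepsilon=1$, and (b) follows.

The final claim follows from (a), (b) and Lemma~\ref{orders}(a).
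\end{proof}

\begin{remark}
Suppose that $W$ is the Weyl group of an acyclic quiver, and that $u$ corresponds to a wide subcategory with projective generator $U$. Then $J(u)$ corresponds to the category $J(U)$ of \cite{bm}. The covers $v$ of $u$ with $J(v)\sqsubseteq J(u)$ correspond to the indecomposable projectives of $J(U)$. Buan and Marsh \cite[Sections 3 and 4]{bm} match these projectives with the summands of the co-Bongartz complement of $U$. The summands which are modules give the $\ll$-covers, and the shifted projective summands give the covers in case (b).
\end{remark}

\begin{proposition}\label{down}
Let $u\ll w$ in $\NC$. Then $J(w)\sqsubseteq J(u)$. The chains of $\ll$-covers from $u$ to $w$ are in bijection with the orderings of $\Delta(J(u))\setminus\Delta(J(w))$. The bijection records the root removed from $\Delta(J(-))$ at each step.
\end{proposition}

\begin{proof}
By Proposition~\ref{middle}, there is a chain of $\ll$-covers from $u$ to $w$. By Lemma~\ref{exchange}, each step of any such chain removes one root from $\Delta(J(-))$. So $J(w)\sqsubseteq J(u)$, and each such chain gives an ordering, which determines the chain.

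Conversely, an ordering gives a chain of $\sqsubseteq$-covers from $J(w)$ to $J(u)$, whose terms have the form $J(u)_A$. Applying $J^{-1}$, we obtain a maximal chain of $[u,w]$. We have $\supp(u)=\supp(w)$ by Lemma~\ref{orders}(a), so all terms of this chain have the same support. By Lemma~\ref{exchange}, its steps are $\ll$-covers.
\end{proof}

\section{Main Theorem}\label{sec-main}

We now define the labelling. Choose a total order $\prec$ on $\Phi(c)$ such that $\hgt\beta<\hgt\gamma$ implies $\beta\prec\gamma$. By Lemma~\ref{finite}, this is a well-order. The labels are symbols $\beta^-$ and $\beta^+$, for $\beta\in\Phi(c)$. Every negative label precedes every positive label, and labels of the same sign are ordered by $\prec$. Thus the set of labels is well-ordered.

For a cover $u\lessdot v$ in $\NC$, we set
$$\lambda(u,v)=\begin{cases}
\delta^+, & \text{if }u\sqsubseteq v\text{ and }\Delta(v)\setminus\Delta(u)=\{\delta\};\\
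\delta^-, & \text{if }u\ll v\text{ and }\Delta(J(u))\setminus\Delta(J(v))=\{\delta\}.
\end{cases}$$
This is well defined by Lemmas~\ref{covers} and \ref{exchange}. Note that $u$ and $\lambda(u,v)$ determine $v$, and that consecutive labels in a chain are distinct. The following is Theorem~\ref{main-int} in its precise form.

\begin{theorem}\label{main}
The map $\lambda$ is an EL-labelling of $\NC(W,c)$.
\end{theorem}

\begin{proof}
Let $u<w$ in $\NC$, and let $m$ be the element with $u\ll m\sqsubseteq w$ given by Proposition~\ref{middle}. Put
$$A^-=\Delta(J(u))\setminus\Delta(J(m)),\qquad A^+=\Delta(w)\setminus\Delta(m).$$

An increasing maximal chain of $[u,w]$ consists of $\ll$-covers followed by $\sqsubseteq$-covers. By the uniqueness of $m$, the two parts meet at $m$. By Proposition~\ref{down}, the chains of $\ll$-covers from $u$ to $m$ correspond, through their labels, to the orderings of $A^-$. The chains of $\sqsubseteq$-covers from $m$ to $w$ correspond in the same way to the orderings of $A^+$. So there is exactly one increasing maximal chain. It lists $A^-$ and then $A^+$, each in the order $\prec$.

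Let $\lambda_0$ be the first label of this chain. We claim that $\lambda_0\leq\lambda(u,v)$ whenever $u\lessdot v\leq w$. There are two cases.

\medskip
\noindent{\bf Case I:} Assume $u\neq m$. Then $\lambda_0=\delta_0^-$, where $\delta_0$ is the least element of $A^-$. If $u\sqsubseteq v$, then $\lambda(u,v)$ is positive and the claim holds.

So assume $u\ll v$. By Lemma~\ref{orders}(a), we have $\supp_w(v)=\supp_w(u)=\Delta(m)$, so $V_v\subseteq V_m$. By Lemma~\ref{linear}(b), it follows that $V_{J(m)}\subseteq V_{J(v)}$. Both $\Delta(J(m))$ and $\Delta(J(v))$ are subsets of the linearly independent set $\Delta(J(u))$. Hence $\Delta(J(m))\subseteq\Delta(J(v))$. Therefore $\lambda(u,v)=\delta^-$ with $\delta\in A^-$, and the claim holds.

\medskip
\noindent{\bf Case II:} Assume $u=m$. Then $\lambda_0=\delta_0^+$, where $\delta_0$ is the least element of $A^+=\Delta(w)\setminus\Delta(u)$. By Lemma~\ref{orders}(b) we have $u\sqsubseteq v$. So $\lambda(u,v)=\gamma^+$ for a root $\gamma\in\Phi(w)$ not lying in $V_u$.

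Expand $\gamma$ in the basis $\Delta(w)$. By Proposition~\ref{simple}(b), all coefficients are non-negative, and some $\delta\in A^+$ has coefficient at least $1$. Hence either $\gamma=\delta$ or $\hgt\delta<\hgt\gamma$. In both cases $\delta_0\preceq\delta\preceq\gamma$, and the claim holds.

\medskip
Since $u$ and $\lambda(u,v)$ determine $v$, the inequality in the claim is strict unless $u\lessdot v$ is the first step of the increasing chain. The rest of that chain is the increasing chain of a shorter interval. By induction on $\ell_T(w)-\ell_T(u)$, the increasing chain therefore lexicographically precedes all other maximal chains of $[u,w]$.
\end{proof}

A pure simplicial complex, possibly infinite, is \emph{shellable} if its facets can be well-ordered so that each facet after the first meets the union of the earlier ones in a non-empty union of faces of codimension one.

\begin{corollary}\label{spheres}
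Let $u<w$ in $\NC$, with $k=\ell_T(w)-\ell_T(u)\geq2$. The order complex of the open interval $(u,w)$ is shellable. It is homotopy equivalent to a wedge of $(k-2)$-spheres, indexed by
$$\{v\in\NC\mid u\sqsubseteq v\ll w\}.$$
\end{corollary}

\begin{proof}
The argument of \cite{bjorner} applies, as we now recall. A maximal chain of $[u,w]$ is determined by its $k$ labels, so the lexicographic order is a well-order on these chains. If a chain $F$ has a descent at an element $x$, then replacing $x$ by the middle term of the increasing chain between its neighbours gives an earlier chain. Conversely, let $F'$ be earlier than $F$. Consider the interval from the point where they first separate to the point where they next meet. There $F$ is not lexicographically first, so it has a descent at an element not in $F'$.

Thus $F$ meets the union of the earlier chains exactly in the faces obtained by omitting a descent. This gives a shelling. By transfinite induction, removing the interiors of the facets with decreasing labels leaves a contractible complex. So there is one sphere for each decreasing chain.

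A decreasing chain consists of $\sqsubseteq$-covers from $u$ to some $v$, followed by $\ll$-covers from $v$ to $w$. Then $u\sqsubseteq v\ll w$. Each such $v$ arises from exactly one decreasing chain. It is obtained by listing $\Delta(v)\setminus\Delta(u)$ and then $\Delta(J(v))\setminus\Delta(J(w))$ in decreasing order, using Proposition~\ref{down}.
\end{proof}

Corollary~\ref{cor-int} follows. Indeed, every open interval is a wedge of spheres of top dimension, and for $u=1$ and $w=c$ the index set consists of the elements with full support.

\section{Examples}\label{sec-ex}

\subsection{Example 1}\label{ex1}
Let $n=2$ and $m=m_{12}\geq3$, and assume $\alpha_1\prec\alpha_2$. The proper part of $\NC$ consists of the $m$ reflections. The chains through $s_1$ and $s_2$ have labels $(\alpha_1^+,\alpha_2^+)$ and $(\alpha_2^+,\alpha_1^+)$. For any other positive root $\beta$ we have $s_\beta\ll c$, and the chain through $s_\beta$ has labels $(\beta^+,\gamma^-)$, where $s_\gamma=cs_\beta$. Only the first chain is increasing. The elements with full support are $c$ and the non-simple reflections, giving $m-1$ spheres of dimension zero.

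If $m=\infty$, the reflections can be indexed so that the factorizations of $c$ are $c=t_kt_{k+1}$, for $k\in\mathbb Z$. An order on the reflections for which just one of these is increasing contains an infinite descending chain. So no well-order on the reflections gives an EL-labelling.

\subsection{Example 2}
Let $W$ be of type $A_3$, with $m_{12}=m_{23}=3$, and let $u=s_{\alpha_1+\alpha_2}$. The space $V_{J(u)}$ is given by $x_1=x_3$, and $\Delta(J(u))=\{\alpha_2,\ \alpha_1+\alpha_2+\alpha_3\}$. There are two maximal chains in $[u,c]$. The first is
$$u\ll s_1s_2\sqsubseteq c,$$
with labels $(\alpha_2^-,\alpha_3^+)$. The second passes through the element $v$ with $\Delta(v)=\{\alpha_1+\alpha_2,\ \alpha_3\}$, and has labels $(\alpha_3^+,\alpha_2^-)$. Its first step is an instance of Lemma~\ref{exchange}(b).

\subsection{Example 3}
Let $W$ be of type $\widetilde A_2$, and let $u=s_{\alpha_1+\alpha_3}$. Now $V_{J(u)}$ is given by $x_1=x_2$, and $\Delta(J(u))=\{\alpha_1+\alpha_2,\ \alpha_3\}$. These two roots generate an infinite dihedral group, so the interval $[u,c]$ is infinite. Its increasing chain is
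$$u\ll s_1s_3\sqsubseteq c,$$
with labels $(\alpha_3^-,\alpha_2^+)$. Every other element $v$ of the open interval satisfies $u\sqsubseteq v\ll c$, and contributes one sphere.

\begin{thebibliography}{99}

\bibitem{abw} C.~A. Athanasiadis, T.~Brady and C.~Watt, \emph{Shellability of noncrossing partition lattices}, Proc. Amer. Math. Soc. 135 (2007), 939--949.

\bibitem{bh} E.~Barnard and E.~J. Hanson, \emph{Exceptional sequences in semidistributive lattices and the poset topology of wide subcategories}, arXiv:2209.11734.

\bibitem{bdsw} B.~Baumeister, M.~Dyer, C.~Stump and P.~Wegener, \emph{A note on the transitive Hurwitz action on decompositions of parabolic Coxeter elements}, Proc. Amer. Math. Soc. Ser. B 1 (2014), 149--154.

\bibitem{bessis} D.~Bessis, \emph{The dual braid monoid}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003), 647--683.

\bibitem{bj} P.~Biane and M.~Josuat-Verg\`es, \emph{Noncrossing partitions, Bruhat order and the cluster complex}, Ann. Inst. Fourier 69 (2019), 2241--2289.

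\bibitem{bjorner} A.~Bj\"orner, \emph{Shellable and Cohen--Macaulay partially ordered sets}, Trans. Amer. Math. Soc. 260 (1980), 159--183.

\bibitem{bw} T.~Brady and C.~Watt, \emph{$K(\pi,1)$'s for Artin groups of finite type}, Geom. Dedicata 94 (2002), 225--250.

\bibitem{bm} A.~B. Buan and B.~R. Marsh, \emph{$\tau$-exceptional sequences}, J. Algebra 585 (2021), 36--68.

\bibitem{cb} W.~Crawley-Boevey, \emph{Exceptional sequences of representations of quivers}, in: Representations of algebras (Ottawa, 1992), CMS Conf. Proc. 14 (1993), 117--124.

\bibitem{crisp} J.~Crisp, \emph{Injective maps between Artin groups}, in: Geometric group theory down under (Canberra, 1996), de Gruyter, 1999, 119--137.

\bibitem{dps} E.~Delucchi, G.~Paolini and M.~Salvetti, \emph{Dual structures on Coxeter and Artin groups of rank three}, Geom. Topol. 28 (2024).

\bibitem{dyer} M.~Dyer, \emph{Reflection subgroups of Coxeter systems}, J. Algebra 135 (1990), 57--73.

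\bibitem{gl} W.~Geigle and H.~Lenzing, \emph{Perpendicular categories with applications to representations and sheaves}, J. Algebra 144 (1991), 273--343.

\bibitem{heng} E.~Heng, \emph{Coxeter quiver representations in fusion categories and Gabriel's theorem}, Selecta Math. 30 (2024).

\bibitem{hk} A.~Hubery and H.~Krause, \emph{A categorification of non-crossing partitions}, J. Eur. Math. Soc. 18 (2016), 2273--2313.

\bibitem{is} K.~Igusa and R.~Schiffler, \emph{Exceptional sequences and clusters}, J. Algebra 323 (2010), 2183--2202.

\bibitem{it} K.~Igusa and G.~Todorov, \emph{Signed exceptional sequences and the cluster morphism category}, arXiv:1706.02041.

\bibitem{int} C.~Ingalls and H.~Thomas, \emph{Noncrossing partitions and representations of quivers}, Compos. Math. 145 (2009), 1533--1562.

\bibitem{paolini} G.~Paolini, \emph{The dual approach to the $K(\pi,1)$ conjecture}, arXiv:2112.05255.

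\bibitem{ps} G.~Paolini and M.~Salvetti, \emph{Proof of the $K(\pi,1)$ conjecture for affine Artin groups}, Invent. Math. 224 (2021), 487--572.

\bibitem{schofield} A.~Schofield, \emph{Semi-invariants of quivers}, J. London Math. Soc. 43 (1991), 385--395.

\end{thebibliography}

\end{document}
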